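\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newenvironment{dem}{\noindent{\bf Proof\/}: }{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bd}{{\bf d}}
\newcommand{\be}{{\bf e}}
\newcommand{\calL}{\mathcal L}
\newcommand{\calR}{\mathcal R}

\title{The full family of Riemann minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.} For every $n\geq 3$ and every $h>0$, we obtain an embedded minimal hypersurface of $\R^{n+1}$ with infinitely many horizontal hyperplanar ends and with a period of slope $h$. Such hypersurfaces were known for small $h$ only. Among simply connected hypersurfaces which have one end per period and contain an $(n-1)$-plane, we prove that there is exactly one for each slope, up to similarity, and none with a vertical period.

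\medskip

{\bf R\'esum\'e.} Pour tous $n\geq3$ et $h>0$, nous obtenons une hypersurface minimale plong\'ee de $\R^{n+1}$, \`a bouts hyperplans horizontaux, dont la p\'eriode est de pente $h$. Elle est unique \`a similitude pr\`es parmi les hypersurfaces simplement connexes qui ont un bout par p\'eriode et contiennent un $(n-1)$-plan, et la p\'eriode ne peut pas \^etre verticale.

\section{Introduction and statement of results}

Riemann's minimal surfaces are embedded, simply periodic surfaces of $\R^3$ with infinitely many horizontal planar ends. They contain a line at the height of each end, and their other horizontal sections are circles. Up to similarities they form a curve which joins the catenoid to the helicoid. D. Hoffman, H. Karcher and H. Rosenberg \cite{HKR} characterized them by the annulus lying between two consecutive lines. W. Meeks, J. P\'erez and A. Ros \cite{MPR} characterized them by their topology and periodicity.

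\medskip

When $n\geq3$, a theorem of W. C. Jagy \cite{Jag} rules out analogues in $\R^{n+1}$ which are foliated by round spheres. S. Kaabachi and F. Pacard \cite{KP} nevertheless produced analogues by connecting parallel hyperplanes with small catenoidal necks. Their method requires the period to be almost horizontal, and they point out that it gives only a part of the family. In this paper we determine the whole family.

\medskip

We fix $n\geq3$ and write points of $\R^{n+1}$ as $X=(x,y,z)\in\R\times\R^{n-1}\times\R$, the last coordinate being vertical. We set $\xi:=(x,y)$ and $\Lambda_0:=\{x=z=0\}$. As in \cite{KP}, $\mathfrak G$ is the group generated by $O(n-1)$, acting on $y$, and by
\[
\tau(x,y,z):=(-x,y,-z).
\]

\begin{definition}
Let $\bd$ be a vector which is not horizontal. A hypersurface $\Sigma\subset\R^{n+1}$ is {\em of Riemann type with period $\bd$} if it is minimal, properly embedded, connected, simply connected and invariant under $\Z\bd$, and if $\Sigma/\Z\bd$ has a single end, which is horizontal and hyperplanar. The last condition means that, away from a compact set, the quotient is the graph $E$ of a function $u(\xi)$, defined outside a ball, such that $u$ has a finite limit and $\nabla u\to0$ at infinity.
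\end{definition}

Theorem 1 of \cite{KP} provides $\mathfrak G$-invariant embedded minimal hypersurfaces with period $\be_1+h\,\be_{n+1}$, for small $h>0$. A period consists of one hyperplane with two balls removed and one neck, so they are of Riemann type. Our first result removes the restriction on $h$.

\begin{theorem}\label{th:1}
For every $h\in(0,\infty)$ there exists a $\mathfrak G$-invariant hypersurface $\Sigma_h\supset\Lambda_0$ of Riemann type with period $\bd_h:=\be_1+h\,\be_{n+1}$. It depends real analytically on $h$ and has the following properties.
\begin{itemize}
\item[(i)] The quotient $\Sigma_h/2\Z\bd_h$ has finite total curvature and is homeomorphic to $S^{n-1}\times S^1$ minus two points. The horizontal sections of $\Sigma_h$ are $(n-1)$-planes at the heights of the ends, and topological spheres at all other heights.
\item[(ii)] The angle $\beta(h)$ between the normal at the origin and the limit normal of the end at height $0$ is an increasing homeomorphism from $(0,\infty)$ onto $(0,\pi)$.
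\item[(iii)] As $h\to\infty$, suitable translates of $h^{-1}\Sigma_h$ subconverge, as pointed hypersurfaces, to the product of a vertical helicoid with $\R^{n-2}$.
\end{itemize}
\end{theorem}

The second result shows that this range of periods is optimal and that the list is complete. Rotational symmetry is not assumed.

\begin{theorem}\label{th:2}
Let $\Sigma$ be of Riemann type with period $\bd$. Assume that $\Sigma$ contains an affine $(n-1)$-plane, which is the case if $\Sigma$ is $\mathfrak G$-invariant. Then $\bd$ is not vertical and $\Sigma$ is similar to $\Sigma_h$, where $h$ is the slope of $\bd$.
\end{theorem}

In particular, the hypersurfaces of \cite{KP} belong to the family $\Sigma_h$. We do not know whether the assumption that $\Sigma$ contains an $(n-1)$-plane can be dropped.

\medskip

The related constructions in higher dimensions \cite{FP,Pac,Cou} are perturbative. Our proof is a continuity argument, in the spirit of \cite{MPR}, and it uses \cite{KP} only to know that one example exists. In place of the Weierstrass representation, we use the Gauss map of the two-dimensional profile of $\Sigma$. We show that it parameterizes a fundamental piece by a hemisphere and that, in this parameterization, the ratio of the distances to the axis of two solutions obeys a maximum principle. Several classical ideas are used along the way: Rad\'o's nodal line argument, as in \cite{Shi,AN}, flux estimates as in \cite{JS}, and moving hyperplanes \cite{Ser,GNN,Sch}.

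\medskip

In Section 2 we describe the Gauss map. Section 3 contains the maximum principle and the proof that every solution is nondegenerate. Section 4 is devoted to a priori estimates and compactness. In Section 5 we prove Theorem \ref{th:1}, together with uniqueness in the $\mathfrak G$-invariant class. Section 6 shows that rotational symmetry is automatic.

\section{The fundamental piece and its Gauss map}

\subsection{Expansion of the ends}

\begin{lemma}\label{le:end}
Let $u$ solve the minimal surface equation outside a ball of $\R^n$. Assume that $u$ is odd in $x$ and that $u$ and $\nabla u$ tend to $0$. Then
\begin{equation}\label{eq:end}
u=M\,x\,|\xi|^{-n}+x\,({\bf b}\cdot y)\,|\xi|^{-n-2}+O(|\xi|^{-n-1}).
\end{equation}
This expansion can be differentiated, and the remainder is controlled by the radius of the ball and by $\|u\|_{C^1}$. If $u>0$ for $x>0$, then $M>0$. The same expansion and sign property hold for a solution $\dot u$ of the linearized equation which is odd in $x$ and tends to $0$.
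\end{lemma}
\begin{dem}
Interior estimates give $\nabla^ku=O(|\xi|^{-k})$. Hence, for $0<\delta<n-2$, the function $|\xi|^{-\delta}$ is a barrier outside a fixed ball, and $\nabla^ku=O(|\xi|^{-\delta-k})$. The equation then yields $\Delta u=O(|\xi|^{-3\delta-4})$. For $\delta$ close to $n-2$ we have $3\delta+2>n+1$, so $u$ differs from a decaying harmonic function by $O(|\xi|^{-n-1})$. This gives (\ref{eq:end}), and $\dot u$ is treated in the same way.

Both $u$ and $\dot u$ solve linear equations without zeroth order term which are invariant under $x\mapsto-x$. The second and first order coefficients differ from those of $\Delta$ by $O(|\xi|^{-2n})$ and $O(|\xi|^{-2n-1})$. The function $x(|\xi|^{-n}+|\xi|^{-n-1})$ has Laplacian $(n+1)x|\xi|^{-n-3}$, so it is a subsolution for $x>0$ and $|\xi|$ large. By Hopf's lemma and the maximum principle, a positive solution dominates a positive multiple of it. Thus $M>0$.
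\end{dem}

\subsection{The fundamental piece}\label{ss:piece}

Let $\Sigma$ be of Riemann type and contain an $(n-1)$-plane. This plane contains a half-line which lies in an end. It is therefore horizontal and at the height of that end, and we choose coordinates in which it is $\Lambda_0$. By Schwarz reflection $\tau\Sigma=\Sigma$, so the function $u$ describing the end $E$ at height $0$ is odd in $x$. The $y$-component of $\bd$ vanishes, for otherwise $\bd+\tau\bd$ would be a nonzero horizontal period and $u$ would be identically $0$. We write $\bd=(a,0,h)$, with $h>0$.

Conversely, suppose that $\Sigma$ is $\mathfrak G$-invariant. The $y$-component of $\bd$ vanishes for the same reason, and the ends have heights $h\Z$ or $h/2+h\Z$. After a translation by $\bd/2$ in the second case, $u$ is odd in $x$, and $\Sigma\supset\Lambda_0$ by analyticity.

\medskip

Since $\Sigma$ is simply connected, each $\Lambda_k:=\Lambda_0+k\bd$ separates it. The components of $\Sigma-\bigcup\Lambda_k$ are thus the vertices of a tree whose edges are the $\Lambda_k$. If $\bd$ fixed a vertex $V$, then $V$ and $\tau V\neq V$ would both be adjacent to every edge, which is impossible in a tree. Hence $\bd$ translates the tree along a line, and this line contains all the edges.

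Consequently $\Lambda_0\cup\Lambda_1$ bounds a closed region $W\subset\Sigma$ whose translates tile $\Sigma$. It is invariant under
\[
\sigma(X):=\tau X+\bd ,
\]
and it is simply connected, being a retract of $\Sigma$ by repeated reflections. Its ends are one half of $E$ and the image of this half by $\sigma$. Changing $x$ into $-x$ if necessary, {\em we assume that this half is $E\cap\{x\geq0\}$}. We will prove that $a>0$ under this convention. By the maximum principle, $0<z<h$ in the interior of $W$. Hence $M>0$ in (\ref{eq:end}).

\subsection{The profile}

Until the end of Section 5 we consider the set $\calR(\bd)$ of $\mathfrak G$-invariant hypersurfaces of Riemann type with period $\bd$ which contain $\Lambda_0$. We set $m:=n-2$.

The {\em profile} of $\Sigma$ is the analytic surface $S:=\Sigma\cap\{y=(r,0,\dots,0)\}$ in the space $\R^3$ with coordinates $(x,r,z)$. We write $P:=(x,z)$ and call $\{r=0\}$ the {\em axis}. The unit normal $N=(N_P,N_r)$ is chosen so that $N\to\be_{n+1}$ along $E$, and we write
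\[
N_P=\rho\,\be(\theta),\qquad \be(\theta):=(-\sin\theta,\cos\theta),\qquad \rho=\sqrt{1-N_r^2}=|\nabla r|.
\]
Let $\kappa_1\geq\kappa_2$ be the eigenvalues of $A:=dN$ on $S$, and let $K:=\kappa_1\kappa_2$. The remaining $m$ principal curvatures of $\Sigma$ are equal to $\kappa_0:=N_r/r$, so that
\begin{equation}\label{eq:min}
\kappa_1+\kappa_2+m\,\kappa_0=0 .
\end{equation}
On the axis the eigenvalues of $A$ are $\kappa_0$ and $-(n-1)\kappa_0$. On $O(n-1)$-invariant functions the Jacobi operator of $\Sigma$ reads
\[
\calL v=r^{-m}\,{\rm div}(r^m\nabla v)+(\kappa_1^2+\kappa_2^2+m\kappa_0^2)\,v .
\]

The surface $D:=W\cap S\cap\{r\geq0\}$ is a retract of $W$. Adding its two ends $\infty_0,\infty_1$, we obtain a closed disk $\bar D$. Its boundary contains the half-lines $L_i:=D\cap\Lambda_i$, which join the points $O_i:=i\,\bd$ to $\infty_i$, for $i=0,1$.

The involution $\sigma$ preserves the orientation of $D$. Otherwise it would fix a curve, $S$ would contain the line $\{P=\bd/2\}$, and there would be an end at height $h/2$. It follows that
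\[
N\circ\sigma=(-N_P,N_r)\quad\mbox{on } D .
\]
It also follows that the rest of $\partial D$ consists of two open arcs in the axis: $\gamma_0$, from $O_0$ to $\infty_1$, and $\gamma_1=\sigma\gamma_0$. Observe that $N_r=0$ on $\partial D$.

\begin{lemma}\label{le:count}
The normal is nowhere vertical, and $N_r>0$ in the interior of $D$. Along $L_0\cup\gamma_0$, from $\infty_0$ to $\infty_1$, the angle $\theta$ increases strictly from $0$ to $\pi$. We have $K<0$ on $\partial D-\{O_0,O_1\}$ and $\kappa_0>0$ on $\gamma_0\cup\gamma_1$. Near $O_0$, $D$ is the graph in the direction $N(O_0)$, over the quadrant $\{s\geq0,\,r\geq0\}$ of its tangent plane, of
\begin{equation}\label{eq:cubic}
g(s,r)=b\,\Big(\frac{n-1}{3}\,s^3-s\,r^2\Big)+O(|(s,r)|^5),\qquad b>0 .
\end{equation}
\end{lemma}
\begin{dem}
The closed surface $\bar S:=(S/\Z\bd)\cup\{\infty\}$ is an annulus with its two boundary circles identified, so $\chi(\bar S)=0$. For a unit vector $\be$ of the $P$-plane, the gradient of $\be\cdot P$ descends to $\bar S-\{\infty\}$, and it vanishes where $N=\pm\be$.

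At such a point, the leading nonconstant term of the harmonic function $\be\cdot P$ on $\Sigma$ is a harmonic polynomial of degree $k\geq2$. Off the axis it is a harmonic polynomial in two variables. On the axis it is a zonal harmonic, and Gegenbauer polynomials have simple roots, all in $(-1,1)$. In both cases its restriction to the tangent plane of $S$ vanishes on $k$ distinct lines. The zero of the gradient is therefore isolated and has index $1-k$.

If $\be$ is vertical, the index at $\infty$ is $0$, because the gradient of $x(x^2+r^2)^{-n/2}$ winds twice along large circles. By the Poincar\'e--Hopf theorem there is then no zero. If $\be$ is not vertical, the index at $\infty$ is $2$, and therefore
\[
\sum\,(k-1)=2 .
\]
Along $L_0\cup\gamma_0$ the normal turns from $\be_{n+1}$ to $-\be_{n+1}$, so it takes one of the values $\pm\be$. If this happens at a point other than $O_0$, we get two zeros in $\bar S$, by using $r\mapsto-r$ on $L_0$ and $\sigma$ on $\gamma_0$. If it happens at $O_0$, then $k\geq3$, since $\be\cdot P$ is odd under $\tau$.

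So this happens at exactly one point of $L_0\cup\gamma_0$, with $k=3$ if the point is $O_0$ and $k=2$ otherwise, and there are no further zeros. This shows that $\theta$ is strictly monotone with total variation $\pi$. It also shows that $N_r\neq0$ inside $D$, that $A\neq0$ on $\partial D-\{O_0,O_1\}$, and that (\ref{eq:cubic}) holds with $b\neq0$.

By (\ref{eq:end}), near $\infty_0$ we have $N_r>0$ inside $D$ and $N_x<0$ on $L_0$. This fixes all the signs. Finally $K<0$ on the boundary follows from $A\neq0$ and (\ref{eq:min}).
\end{dem}

We denote by $\beta\in(0,\pi)$ the value of $\theta$ at $O_0$.

\medskip

The function $z$ has no critical point and is monotone on $\gamma_0$ and $\gamma_1$. Each set $D\cap\{z=c\}$, $0<c<h$, is thus a single arc from $\gamma_0$ to $\gamma_1$. Along this arc $x$ is strictly monotone, because $N_r>0$. Hence the interior of $D$ is a graph, in the $r$ direction, over the region $\Omega$ of the strip $\{0<z<h\}$ which lies to the right of $\gamma_0$ and to the left of $\gamma_1$.

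Property (i) of Theorem \ref{th:1} follows for every element of $\calR(\bd)$. Indeed, the curvature is $O(|\xi|^{-n-1})$, and the orbit space of the compactification of $\Sigma/2\Z\bd$ is an annulus bounded by the axis.

\subsection{The principal curvatures of the profile}

\begin{proposition}\label{pr:curv}
In the interior of $D$ we have $\kappa_1>\kappa_0>0$ and $\kappa_2<-(n-1)\kappa_0$.
\end{proposition}
\begin{dem}
For a unit vector $\be$ of the $P$-plane and $c\in\R$, set
\[
J:=(\be\cdot P-c)\,N_r-r\,\be\cdot N_P .
\]
The functions $N_r\,y^1/|y|$ and $J\,y^1/|y|$ are the Jacobi fields of a translation and of a rotation. Hence
\begin{equation}\label{eq:mode1}
\calL N_r=m\,r^{-2}N_r,\qquad \calL J=m\,r^{-2}J .
\end{equation}
The map $Z:=X-N/\kappa_0$ takes its values in the $P$-plane, and $\be\cdot Z-c=J/N_r$. This function is not constant, since $J\not\equiv0$ on $L_0$, and it solves ${\rm div}(r^mN_r^2\nabla\,\cdot\,)=0$.

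We claim that $\be\cdot Z$ has no critical point. Critical points have negative index and persist when $\be$ is perturbed, so we may assume that $\be$ is not horizontal. Suppose that $q$ is a critical point and take $c=\be\cdot Z(q)$. Then $q$ is the vertex of at least four sectors in which $J$ has alternating signs.

Let $U$ be a nodal domain of $J$ which contains one of these sectors, say with $J>0$. We show that $\bar U$ contains a point of $L_0\cup L_1$ where $J>0$. By (\ref{eq:end}), $J=-r(\be\cdot N(\infty_i)+o(1))$ near $\infty_i$, so this is clear if $U$ is unbounded. If $U$ is bounded and there is no such point, then $J=0$ on the piecewise analytic curve $\partial U$. Green's formula and (\ref{eq:mode1}) give $\int_{\partial U}r^mN_r\,\partial_\nu J=0$, contrary to Hopf's lemma.

Thus four consecutive sectors can be joined to $L_0\cup L_1$ by paths along which $J$ keeps its sign. On these half-lines $J=-r\,\be\cdot N$. By Lemma \ref{le:count}, the sets $\{\be\cdot N>0\}$ and $\{\be\cdot N<0\}$ are two disjoint arcs of $\partial\bar D$. Closing up the positive paths along one arc and the negative paths along the other, we get two closed curves in a disk which meet only at $q$ and cross there. This is impossible, and the claim is proved.

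Hence $dZ$ is injective. Since $\nabla\kappa_0=(A-\kappa_0)\nabla r/r$, a principal direction with curvature $\kappa_0$ would lie in the kernel of $dZ$. So $\kappa_1$ and $\kappa_2$ never equal $\kappa_0$. Near $L_0-\{O_0\}$ we have $\kappa_1>\kappa_0>\kappa_2$, and this persists by connectedness. The last inequality of the statement follows from (\ref{eq:min}).
\end{dem}

In particular $K<0$. Being proper, $N$ is a diffeomorphism from the interior of $D$ onto the hemisphere $S^2_+:=\{N_r>0\}$. It extends to a homeomorphism of the closed disks. The preimage $C$ of the pole is the only fixed point of $\sigma$ in $D$, and the only critical point of $r$. We set
\[
R:=r(C).
\]

We use $\theta$ and $t:=N_r$ as coordinates on $D-\{C\}$. Then $\partial_tX=\rho^{-2}A^{-1}\nabla r$, so $\partial_tr$ lies between $1/\kappa_2$ and $1/\kappa_1$. Proposition \ref{pr:curv} gives
\begin{equation}\label{eq:rt}
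-\frac{r}{(n-1)\,t}<\partial_tr<\frac rt .
\end{equation}
Moreover $N\cdot\partial_tX=0$ gives $|\partial_t(P\cdot\be(\theta))|=t\,|\partial_tr|/\rho\leq r/\rho$. Integrating from $t=1$, we obtain on $D$
\begin{equation}\label{eq:est}
\kappa_0\leq\frac1R,\qquad N_r\leq\Big(\frac Rr\Big)^{n-1},\qquad |(P-\bd/2)\cdot\be(\theta)|\leq c_nR ,
\end{equation}
where $c_n:=\int_0^1t^{-\frac1{n-1}}(1-t^2)^{-\frac12}\,dt<\infty$.

\section{Linear analysis}

\subsection{A maximum principle at fixed normal}

Where $K\neq0$, we associate with a function $v$ on $S$, even in $r$, the vector field and the function
\[
Y:=v\,N+A^{-1}\nabla v,\qquad w:=Y_r/r .
\]
In the deformation of $S$ with normal speed $v$, $Y$ is the velocity of the point which has a prescribed normal. The function $w$ extends smoothly across the axis. We need two cases.
\begin{itemize}
\item[(a)] $v$ is an $O(n-1)$-invariant Jacobi field.
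\item[(b)] $v=(X'-X)\cdot N$, where $X'$ is the point with the same normal as $X$ on a second profile $S'$. We assume that $K'<0$ and that $r'/r$ extends to a smooth positive function. Differentiating $v$, we find $Y=X'-X$ and $w=r'/r-1$.
\end{itemize}

\begin{lemma}\label{le:max}
In both cases, if $w$ has a local extremum at a point $q$ where $K<0$, then near $q$ the function $w$ is constant and $Y=wX+T$, where $T$ is a constant vector of the $P$-plane.
\end{lemma}
\begin{dem}
Choose $T$ such that $Y(q)=w(q)X(q)+T$. In case (a), subtract from $v$ the Jacobi field $(w(q)X+T)\cdot N$. In case (b), replace $S$ by $(1+w(q))S+T$. This reduces the problem to the case where $Y(q)=0$ and $w(q)=0$. We assume that $v\not\equiv0$ and show that $w$ changes sign near $q$.

In Euclidean coordinates $\zeta$ on $T_qS$ we have $v=p+O(|\zeta|^{k+1})$, where $p\neq0$ is homogeneous of degree $k\geq2$. In case (a), $p$ is harmonic: in two variables if $q$ is off the axis, and as a function on $T_q\Sigma$ if $q$ is on the axis.

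In case (b), write the two hypersurfaces as graphs over their common tangent space. The difference of the graphs solves a linear elliptic equation, so its leading term is harmonic in the same sense. If this term has degree $k\geq3$, then $X'-X=O(|\zeta|^{k-1})$ and this term is equal to $p$. If it has degree $2$, then $\nabla^2v(q)=AA'^{-1}(A-A')$. This has negative determinant, because $A-A'$ is trace free and nonzero. So $p$ is then an indefinite quadratic form.

We now examine $Y_r=v\,N_r+\langle\nabla v,A^{-1}\nabla r\rangle$ in three situations.

If $r(q)\neq0$ and $\nabla r(q)\neq0$, the leading term of $Y_r$ is the derivative of $p$ in a nonzero direction. This is a nonzero harmonic polynomial of positive degree, so it changes sign.

If $\nabla r(q)=0$, say $N_r(q)=1$, then $\nabla r=-A\zeta+O(|\zeta|^2)$. The leading term of $Y_r$ is $p-\zeta\cdot\nabla p=(1-k)p$, which changes sign.

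If $q$ is on the axis, the condition $w(q)=0$ forces $k\geq3$. Indeed, in case (b) it gives $\kappa_0=\kappa_0'$ and hence $A=A'$. In case (a) it gives $\partial_r^2v(q)=0$, and a zonal harmonic of degree $2$ with this property vanishes. Since $Y_r$ is odd in $r$,
\[
w=\frac{\partial_rp}{\kappa_0(q)\,r}+O(|\zeta|^{k-1}).
\]
Here $p$ solves $p_{ss}+p_{rr}+\frac mr\,p_r=0$, where $\zeta=(s,r)$. So $\partial_rp/r$ is a nonzero polynomial of degree $k-2\geq1$ which solves the same equation with $m+2$ in place of $m$. It is harmonic in $\R^{n+2}$, and therefore changes sign.
\end{dem}

\subsection{Nondegeneracy}

We say that a function $v$ on $\Sigma$ is {\em equivariant} if the vector field $vN$ is invariant under $\mathfrak G$ and $\Z\bd$. Such a function vanishes on each $\Lambda_k$ and satisfies $v\circ\sigma=v$.

\begin{proposition}\label{pr:nondeg}
An equivariant Jacobi field which tends to $0$ at the ends is identically $0$.
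\end{proposition}
\begin{dem}
Assume that $v\not\equiv0$ is such a field. By Lemma \ref{le:end}, $v=O(|\xi|^{1-n})$, with the corresponding bounds for derivatives.

\medskip

\noindent{\em Step 1. Every nodal domain of $v$ in $D$ is $\sigma$-invariant.} Let $\psi:=r^mN_r$. In the orthonormal frame $(\nabla r/\rho,\be'(\theta))$ we have, using (\ref{eq:min}),
\[
\rho\,\nabla\theta=(A_{12},A_{22}),\qquad \nabla\psi=r^m\rho\,(A_{11}+m\kappa_0,A_{12})=r^m\rho\,(-A_{22},A_{12}).
\]
So $\nabla\psi\perp\nabla\theta$ and $|\nabla\psi|=r^m\rho^2|\nabla\theta|$. By (\ref{eq:rt}) and (\ref{eq:est}), $\psi$ increases from $0$ to $R^m$ along each meridian. Hence $(\theta,\psi)\in S^1\times(0,R^m)$ are coordinates on the interior of $D-\{C\}$, in which $\sigma$ is the shift $\theta\mapsto\theta+\pi$.

Suppose that a nodal domain $U$ is disjoint from $\sigma U$, and set $f:=v\,({\bf 1}_U-{\bf 1}_{\sigma U})$. This function is Lipschitz and odd under $\sigma$, so $f(C)=0$ and $\phi:=f/\rho$ is bounded. Integration by parts gives
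\[
Q(f):=\int_D\big(|\nabla f|^2-(\kappa_1^2+\kappa_2^2+m\kappa_0^2)f^2\big)\,r^m=0 .
\]
Since $\calL N_P=0$, we have $\calL\rho=\rho\,|\nabla\theta|^2$. A second integration by parts gives
\[
Q(f)=\int_D\rho^2\big(|\nabla\phi|^2-|\nabla\theta|^2\phi^2\big)r^m=\iint\big(\phi_\theta^2-\phi^2+r^{2m}\rho^4\phi_\psi^2\big)\,d\theta\,d\psi .
\]
There are no boundary terms: $f=0$ on $L_0\cup L_1$, $r^m=0$ on the axis, $\rho(C)=0$, and $f$ decays at the ends.

On each circle $\psi={\rm const}$, the function $\phi$ has mean zero. By Wirtinger's inequality, $\phi$ must be a linear combination of $\cos\theta$ and $\sin\theta$ with constant coefficients. It vanishes on $L_0$, along which $\theta$ is not constant. So $f=0$, a contradiction.

\medskip

\noindent{\em Step 2. Up to a sign, $v\geq0$ near $\partial\bar D$.} By Step 1, each nodal domain contains a path from a point to its image by $\sigma$ which avoids $C$. It therefore contains a Jordan curve surrounding $C$, and any two of these curves are nested. Since $v$ is analytic across $\partial D$, some nodal domain reaches $\partial D$. All the others must then lie inside its Jordan curve, which proves the assertion.

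\medskip

\noindent{\em Step 3. The function $w$ is positive.} Where $S$ is a graph $g(s,r)$, let $\dot g:=v\sqrt{1+|\nabla g|^2}$ be the corresponding variation of $g$. The point with prescribed gradient moves with velocity $-(\nabla^2g)^{-1}\nabla\dot g$, so
\[
w=\frac{g_{sr}\,\dot g_s-g_{ss}\,\dot g_r}{r\,\det\nabla^2g}.
\]
At $O_0$, Step 2 and Hopf's lemma give $\dot g=c\,s+O(|(s,r)|^3)$ with $c>0$. Using (\ref{eq:cubic}) and the evenness in $r$, we find
\[
w=\frac{c+o(1)}{2b\,((n-1)s^2+r^2)}\longrightarrow+\infty .
\]
At $\infty_0$, let $g_0:=x|\xi|^{-n}$. Step 2 and Lemma \ref{le:end} show that the leading terms of $g$ and $\dot g$ are $Mg_0$ and $\dot Mg_0$, with $M,\dot M>0$. In the variables $(x,r)$,
\begin{equation}\label{eq:dipole}
\det\nabla^2g_0=-n^2\big((n-1)x^2+r^2\big)|\xi|^{-2n-4},\qquad \nabla^2g_0\,(x,r)^T=-n\,\nabla g_0 .
\end{equation}
Therefore $w\to\dot M/(nM)>0$. By symmetry, the same limits hold at $O_1$ and $\infty_1$.

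If $w$ were not positive, it would attain its minimum at a point of $D-\{O_0,O_1\}$. Now $w$ is invariant under the reflections across $L_0$, $L_1$ and the axis, so this point would be a local minimum on $S$. By Lemma \ref{le:max} and analyticity $w$ would be constant, which it is not.

\medskip

\noindent{\em Step 4.} In the coordinates $(\theta,t)$ we have $Y_r=tv+\rho^2\partial_tv$, so that
\[
\partial_t(v/\rho)=r\,w/\rho^3>0 .
\]
Together with Step 2, this gives $v>0$ in the interior of $D$. On the other hand, Green's formula and (\ref{eq:mode1}) yield
\[
0=\int_D(v\,\calL N_r-N_r\,\calL v)\,r^m=m\int_Dv\,N_r\,r^{m-2}.
\]
This contradiction completes the proof.
\end{dem}

\section{Nonlinear analysis}

\subsection{Bounds for the size of the neck}

\begin{lemma}\label{le:R}
If $\Sigma\in\calR(\bd)$, then $a>0$ and
\begin{equation}\label{eq:R}
\frac{h}{2c_n}\leq R\leq2(n-1)\,h\,\frac{|\bd|^2}{a^2}.
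\end{equation}
Moreover $\beta\to0$ as $h/a\to0$, and $\beta\to\pi$ as $h/a\to\infty$, uniformly in $\Sigma$.
\end{lemma}
\begin{dem}
The lower bound is the last estimate of (\ref{eq:est}), evaluated at $\infty_0$.

Regard $N_P$ as a vector field on $\Omega$. Its divergence is $\kappa_1+\kappa_2=-m\kappa_0$. It equals the outer unit normal on $\gamma_0\cup\gamma_1$. It tends to the inner unit normal on the half-lines $\{z=0,\,x>0\}$ and $\{z=h,\,x<a\}$, because the corresponding points of $D$ tend to $\infty_0$ and $\infty_1$. The unit tangent of $\gamma_0$ is $(\cos\theta,\sin\theta)$, and, with $\ell$ the arc length,
\begin{equation}\label{eq:turn}
\frac{d\theta}{d\ell}=(n-1)\kappa_0\leq\frac{n-1}R .
\end{equation}
We apply the divergence theorem in $\Omega\cap\{|x-a/2|<\lambda\}$ and let $\lambda\to\infty$. The lengths of the vertical sides tend to $0$, and we obtain
\[
2a=m\int_\Omega\kappa_0+2\int_{\gamma_0}(1+\cos\theta)\,d\ell .
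\]
Hence $a>0$. By (\ref{eq:turn}) we also get $(n-1)a\geq R\,(\pi-\beta-\sin\beta)$. With the lower bound for $R$, this shows that $\beta\to\pi$ as $h/a\to\infty$.

Define $\omega\in(0,\pi/2)$ by $\tan\omega=a/h$. Suppose first that $\pi-\beta\geq\omega$. Then (\ref{eq:turn}) gives
\[
h=\int_{\gamma_0}\sin\theta\,d\ell\geq\frac{R\,(1+\cos\beta)}{n-1}\geq\frac{R\,\sin^2\omega}{2(n-1)},
\]
which is the upper bound in (\ref{eq:R}).

Suppose now that $\pi-\beta<\omega$. Then $\gamma_0\subset\{x<0\}$, while $\gamma_1$ descends to the right of $\bd$ with slope less than $a/h$ in absolute value. So $\bar\Omega$ contains the right triangle with vertices $0$, $\bd$ and $(|\bd|^2/a,0)$. The flux of $N_P$ across $[0,\bd]$ vanishes, since $N_P\circ\sigma=-N_P$. The divergence theorem in this triangle and (\ref{eq:est}) give
\[
\frac{|\bd|^2}{a}-\frac{h\,|\bd|}{a}\leq\frac mR\,\frac{h\,|\bd|^2}{2a}.
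\]
Since $|\bd|-h\geq a^2/(2|\bd|)$, we get $R\leq m\,h\,|\bd|^2/a^2$.

Finally, (\ref{eq:est}) on $L_0$ gives $a\sin\theta\leq h+2c_nR$ for all $\theta\in[0,\beta]$. By (\ref{eq:R}), $\beta\to0$ as $h/a\to0$.
\end{dem}

\subsection{Compactness}

\begin{proposition}\label{pr:comp}
Let $\Sigma_j\in\calR(\bd_j)$, where $\bd_j\to\bd=(a,0,h)$ and $h>0$. Then the $\Sigma_j$ have uniformly bounded curvature. If in addition $R_j$ is bounded, a subsequence converges smoothly on compact sets, with multiplicity one, to an element of $\calR(\bd)$. In this case the functions $u_j$ are defined outside a fixed ball and (\ref{eq:end}) holds uniformly.
\end{proposition}
\begin{dem}
{\em Step 1. Curvature bound.} By (\ref{eq:est}) and (\ref{eq:R}), $\kappa_0$ is uniformly bounded. Suppose that the maximum $\mu_j$ of the curvature of $\Sigma_j$, attained at $q_j\in D_j$, tends to infinity. The pointed surfaces $\mu_j(S_j-q_j)$ subconverge to a complete, nonflat, immersed minimal surface $S_\infty\subset\R^3$.

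If $\mu_j\,r(q_j)$ is bounded, then $N_r=r\kappa_0$ vanishes in the limit and $S_\infty$ is flat. So the axis recedes to infinity. At most one of the lines $S_j\cap\Lambda_k$ remains at bounded distance, and each compact part of $S_\infty$ is a limit of subsets of two copies of $D_j$. Since $\int_{D_j}|K|=2\pi$, the total curvature of $S_\infty$ is at most $4\pi$. By Osserman's theorem \cite{Oss}, $S_\infty$ is a catenoid or Enneper's surface.

Enneper's surface has transverse self-intersections, so it is not a limit of embedded surfaces. On a catenoid $N_r$ changes sign. This forces one of the lines to survive in the limit, but a catenoid contains no line. The curvature is therefore bounded.

\medskip

\noindent{\em Step 2. If $R_j$ is bounded, $q_j\in D_j$ and $|q_j|\to\infty$, then $|N_z(q_j)|\to1$.} Suppose first that $|x(q_j)|\to\infty$. By (\ref{eq:est}), $N_x\to0$ on intrinsic balls of fixed radius about $q_j$. Hence $K(q_j)\to0$, and $\kappa_0(q_j)\to0$ by Proposition \ref{pr:curv}. Since $N_r=r\kappa_0$ and $N_r\leq(R_j/r)^{n-1}$, we also get $N_r(q_j)\to0$.

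Suppose next that $r(q_j)\to\infty$. By (\ref{eq:est}), $N_r$ and $\kappa_0$ tend to $0$ on these balls. So the pointed surfaces $S_j-q_j$ subconverge to a plane which contains the $r$ direction. If this plane were not horizontal, the curve $\{r=r(q_j)\}$ would cross the slab $\{0\leq z\leq h_j\}$, and so it would contain an arc of $D_j$ from $L_0$ to $L_1$. This level set is regular and meets each $L_i$ once, transversally. The arc would then be $\sigma$-invariant and would contain $C$, although $r(q_j)>R_j$.

\medskip

\noindent{\em Step 3. Convergence.} By Step 2 there is $\varrho$, independent of $j$, such that $|N_z|\geq1/2$ on $W_j\cap\{|\xi|>\varrho\}$. The part of this set where $N_z>0$ does not meet $\Lambda_1$, because $\Lambda_1\cap\{|\xi|>\varrho\}$ is connected and $N_z<0$ near $\infty_1$. Together with its image by $\tau$, this part is a covering of $\{|\xi|>\varrho\}$, and it has one sheet near infinity. It is thus the graph of $u_j$, with $|u_j|\leq h_j$ and $|\nabla u_j|\leq2$. Lemma \ref{le:end} applies uniformly. The other end of $W_j$ is obtained by applying $\sigma$.

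The remaining compact part of $W_j$ is connected and has bounded curvature. Its volume is $\frac1n\int X\cdot\nu$, the integral being taken over its boundary, so it is bounded too. A subsequence of $\Sigma_j$ therefore converges smoothly to a connected, properly embedded minimal hypersurface. The multiplicity is constant, and it equals one along the ends. So the limit is diffeomorphic to $\Sigma_j$ for large $j$, and it belongs to $\calR(\bd)$.
\end{dem}

\section{The continuity argument}

\subsection{Existence for all slopes}

Let $\mathcal M$ be the set of pairs $(h,\Sigma)$ with $h>0$ and $\Sigma\in\calR(\bd_h)$. It is not empty, by \cite{KP}.

Fix $(h,\Sigma)\in\mathcal M$, $\alpha\in(0,1)$ and $\delta\in(0,n-2)$. Let $\mathcal C^{k,\alpha}_{-\delta}$ be the weighted H\"older space of equivariant functions on $\Sigma$ which decay like $|\xi|^{-\delta}$ along $E$. The manifold $\Sigma/2\Z\bd_h$ is asymptotically Euclidean. So its Laplacian is an isomorphism from $\mathcal C^{2,\alpha}_{-\delta}$ onto $\mathcal C^{0,\alpha}_{-\delta-2}$, and $\calL$ is a compact perturbation of it. By Proposition \ref{pr:nondeg}, $\calL$ is an isomorphism as well.

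The map $T_{h'}(x,y,z):=(x,y,h'z/h)$ commutes with $\mathfrak G$, preserves horizontal hyperplanes and sends $\bd_h$ to $\bd_{h'}$. Consider the mean curvature of the hypersurface parameterized by $T_{h'}(X+vN)$. It is a real analytic function of $(h',v)\in\R\times\mathcal C^{2,\alpha}_{-\delta}$ near $(h,0)$, with values in $\mathcal C^{0,\alpha}_{-\delta-2}$. Its differential in $v$ at $(h,0)$ is $-\calL$.

By the implicit function theorem, for $h'$ close to $h$ there is a unique small zero $v_{h'}$, and it depends analytically on $h'$. The corresponding hypersurface is embedded, since $\Sigma$ has a uniform tubular neighborhood, and it belongs to $\calR(\bd_{h'})$.

Now let $(h_j,\Sigma_j)\in\mathcal M$ with $h_j\to h\in(0,\infty)$. By Lemma \ref{le:R} and Proposition \ref{pr:comp}, a subsequence converges to some $\Sigma\in\calR(\bd_h)$. The ends decay uniformly like $|\xi|^{1-n}$. Hence $T_{h_j}^{-1}\Sigma_j$ is the normal graph over $\Sigma$ of a function which tends to $0$ in $\mathcal C^{2,\alpha}_{-\delta}$. For large $j$, this function is $v_{h_j}$.

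The projection $\mathcal M\to(0,\infty)$ is thus a proper local homeomorphism. So $\mathcal M$ is a nonempty disjoint union of analytic families, each defined for all $h\in(0,\infty)$. We let $\Sigma_h$ be one of them. Along each family $\beta$ is analytic and, by Lemma \ref{le:R}, takes every value in $(0,\pi)$. The coefficient $M$ is continuous, because (\ref{eq:end}) is locally uniform.

\subsection{Uniqueness}

Through the Gauss map we regard $r$ as a function on $S^2_+$. The function $M^{-1/n}\,r$ is invariant under dilations of $\Sigma$.

\begin{lemma}\label{le:order}
If two elements of $\mathcal M$ satisfy $\beta<\beta'$, then $M^{-1/n}\,r\leq M'^{-1/n}\,r'$ on $S^2_+$.
\end{lemma}
\begin{dem}
Dilate so that $M=M'=1$, and set $\lambda:=r'/r$. This function is $\pi$-periodic in $\theta$. We examine it along the equator.

For $\theta\in(0,\beta)$ both points lie on the half-lines, and for $\theta\in(\beta',\pi)$ both lie on the axis. In both ranges $\lambda$ extends by reflection as a smooth positive function, and Lemma \ref{le:max} applies.

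For $\theta\in[\beta,\beta')$ we have $r\to0$ while $r'$ has a positive limit, so $\lambda\to\infty$. At $\theta=\beta'$ we have $\lambda=\kappa_0/\kappa_0'\to\infty$, because $\kappa_0'$ vanishes at $O_0$ by (\ref{eq:cubic}).

At $\theta=0$ we claim that $\lambda\to1$. Corresponding points satisfy $\nabla u(\xi)=\nabla u'(\xi')$. On the quadrant $\{x\geq0,\,r\geq0\}$ the map $\nabla g_0$ is homogeneous. It is also injective, since by (\ref{eq:dipole}) its argument is strictly monotone, with total variation $\pi$. So (\ref{eq:end}) gives $|\xi'-\xi|=o(|\xi|)$, which proves the claim in the region $r\geq x$. In the region $r\leq x$, we also use $u_r(\xi)=u'_r(\xi')$, together with the expansion
\[
u_r=-n\,x\,r\,|\xi|^{-n-2}(1+o(1))
\]
and its analogue for $u'$.

If $\inf\lambda<1$, the infimum is therefore attained at a point where Lemma \ref{le:max} applies. Then $\lambda$ is constant by analyticity, although it is unbounded.
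\end{dem}

Let $\beta_0=\beta(\Sigma_h)$ be a regular value of $\beta$ along our family, and let $\Sigma'$ be any element of $\mathcal M$ with $\beta'=\beta_0$. Then $\Sigma_h$ is a limit of elements with $\beta<\beta_0$, and also of elements with $\beta>\beta_0$. Lemma \ref{le:order} shows that $r'/r$ is constant.

By Lemma \ref{le:max}, $D'$ is the image of $D$ under a dilation and a translation. This map sends $O_0$ to $O_0'$ and $O_1$ to $O_1'$, and both periods have $a=1$. So it is the identity and $\Sigma'=\Sigma_h$.

Each regular value is thus taken exactly once on $\mathcal M$. Since every family takes it, there is only one family:
\begin{equation}\label{eq:uniq}
\calR(\bd_h)=\{\Sigma_h\}\qquad\mbox{for all } h>0 .
\end{equation}
Moreover the analytic function $h\mapsto\beta(\Sigma_h)$ has no local extremum, since nearby regular values would be taken twice. This proves (ii).

\subsection{The limit of large slopes}

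Let $h_j\to\infty$ and rescale by $h_j^{-1}$, so that the periods tend to $\be_{n+1}$. If the rescaled $R_j$ had a bounded subsequence, Proposition \ref{pr:comp} would give an element of $\calR(\be_{n+1})$, contrary to Lemma \ref{le:R}. So $R_j\to\infty$ and $\kappa_0\to0$.

By the curvature bound, the rescaled profiles, pointed at $C$ and translated in the $r$ direction, subconverge to a complete minimal surface $S_\infty$ of bounded curvature. At the base point $N_r=1$. The surface $S_\infty$ is simply connected, because $S_j\cap\{r>0\}$ is simply connected and has $K\leq0$.

By the maximum principle, $N_r\neq0$ on $S_\infty$ away from the planes $\{z\in\Z\}$. Two sheets of $S_\infty$ cannot cross, since the $S_j$ are embedded. They cannot coincide either, since the $D_j$ are graphs. So $S_\infty$ is embedded.

By \cite{MR}, a complete embedded simply connected minimal surface of bounded curvature is a plane or a helicoid. Now $S_\infty\cap\{z=0\}$ is contained in a line parallel to the $r$ direction. This excludes the plane $\{r={\rm const}\}$, and it forces the axis of the helicoid to be vertical. This proves (iii) and completes the proof of Theorem \ref{th:1}.

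\section{Rotational symmetry}

By \S\ref{ss:piece}, Lemma \ref{le:R} and (\ref{eq:uniq}), Theorem \ref{th:2} is a consequence of the following result.

\begin{proposition}
A hypersurface of Riemann type which contains $\Lambda_0$ is $O(n-1)$-invariant after a translation in $y$.
\end{proposition}
\begin{dem}
We use the notation of \S\ref{ss:piece}. Since $M>0$, a translation in $y$ makes ${\bf b}=0$ in (\ref{eq:end}). Then $u=x\,U$, where
\[
U=M|\xi|^{-n}+O(|\xi|^{-n-2}),
\]
and this expansion can be differentiated. It is enough to prove that $W$ is symmetric about $\{y^1=0\}$, for any choice of orthonormal coordinates $y$.

Let $\xi^\lambda$ be the reflection of $\xi$ across $\{y^1=\lambda\}$. Given $\lambda_0>0$, there is $\varrho$ such that
\begin{equation}\label{eq:gnn}
U(\xi^\lambda)>U(\xi)\qquad\mbox{if}\quad y^1>\lambda\geq\lambda_0\ \mbox{ and }\ |\xi^\lambda|\geq\varrho .
\end{equation}
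This is clear when $|\xi|\geq2|\xi^\lambda|$. Otherwise, as in \cite{GNN}, the principal term contributes at least $c\,\lambda(y^1-\lambda)|\xi|^{-n-2}$ to the difference, and the remainder at most $c'(y^1-\lambda)|\xi|^{-n-3}$.

The hypersurface $W$ divides the slab $\{0<z<h\}$ into two components. Let $\mathcal O$ be the one which, near infinity, consists of $\{0<z<u\}$ and its image by $\sigma$. We call $\lambda$ {\em admissible} if the reflection of $\mathcal O\cap\{y^1>\lambda\}$ is contained in $\mathcal O$.

By Hopf's lemma, $\mathcal O$ contains a wedge $\{0<z<\epsilon x,\ |\xi|\leq\varrho\}$. Since $U=O(\lambda^{-n})$ on $\{y^1>\lambda\}$, this wedge, (\ref{eq:gnn}) and the symmetry $\sigma$ show that all large $\lambda$ are admissible. Let $\lambda_*\geq0$ be the smallest number such that all $\lambda>\lambda_*$ are admissible, and suppose that $\lambda_*>0$.

By (\ref{eq:gnn}), $\Sigma$ is not symmetric about $\{y^1=\lambda_*\}$. By analyticity it does not coincide with its reflection on any open set. The reflection $W^*$ of $W\cap\{y^1\geq\lambda_*\}$ lies in $\bar{\mathcal O}$. At a point of tangency of $W^*$ and $W$, the difference of the two local graphs solves a linear elliptic equation and has a sign on the relevant side. This gives the following facts.
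\begin{itemize}
\item By the strong maximum principle, $W^*$ and $W$ are disjoint away from $\Lambda_0\cup\Lambda_1\cup\{y^1=\lambda_*\}$.
\item By Hopf's lemma, they are transverse at the points which lie on exactly one of $\Lambda_0\cup\Lambda_1$ and $\{y^1=\lambda_*\}$.
\item At a point of $\Lambda_i\cap\{y^1=\lambda_*\}$, the difference has a sign in a quadrant and is odd across both of its walls. Its leading term is harmonic, so it is a nonzero multiple of the product of the two coordinates. This is Serrin's corner lemma \cite{Ser}.
\end{itemize}
On compact sets, these strict inequalities persist for $\lambda$ close to $\lambda_*$. Outside a compact set we have (\ref{eq:gnn}). So all $\lambda$ close to $\lambda_*$ are admissible, a contradiction.

Hence $\lambda_*=0$. The same holds for the opposite direction, so $\mathcal O$ and $W$ are symmetric about $\{y^1=0\}$.
\end{dem}

\end{document}
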